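\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title[Bilinear sums beyond the double large sieve]{Bilinear sums beyond the double large sieve and the fourfold divisor function in short intervals}
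\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the double large sieve estimate for bilinear exponential sums with phase $T(m/M)^\alpha(n/N)^\beta$ can be improved by a power of $T$ throughout the range $M,N\leq T^{1-\eta}$. The only exceptions occur when one exponent is $1$ and the other is the reciprocal of a positive integer, and there the estimate is sharp. We deduce that the fourfold divisor function has its expected average on every interval $(x,x+y]$ with $x^{1/2-o(1)}\leq y\leq x$, which goes below the square-root threshold of Hardy and Littlewood. The proof rests on an uncertainty principle for two unitary flows whose generators have a long non-vanishing commutator.
\end{abstract}

\maketitle

\section{Introduction}

This paper has two main results. The first determines the monomial phases for which the double large sieve estimate for bilinear exponential sums admits a power saving in its whole natural range. The second is the asymptotic formula for the fourfold divisor function in all intervals of length $\sqrt x$, and in somewhat shorter ones. In both problems the existing arguments come down to the fact that a certain operator is unitary. We show that two vectors supported on lattices cannot be matched by this operator.

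Fix non-zero real numbers $\alpha$ and $\beta$. For $T,M,N\geq1$ and complex sequences $a$ and $b$, consider
$$\sB(a,b)=\sum_{M\leq m\leq 2M}\,\sum_{N\leq n\leq2N}a_mb_n\exp\left(iT\Big(\frac mM\Big)^\alpha\Big(\frac nN\Big)^\beta\right).$$
These are the basic Type II sums of divisor and lattice point problems. When $M,N\leq T$, the double large sieve of Bombieri and Iwaniec \cite{BI} gives
\begin{equation}\label{eq:dls}
\sB(a,b)\ll T^{1/2}\norm a\norm b,
\end{equation}
where the norms are those of $\ell^2$ (see Fouvry and Iwaniec \cite{FI}). A single row or column shows that the factor $T^{1/2}$ cannot be replaced by anything smaller in order than $\max(M,N)^{1/2}$. Hence a power saving in \eqref{eq:dls} requires that $M,N\leq T^{1-\eta}$ for some $\eta>0$.

There is also an arithmetic obstruction. Suppose that $\alpha=1$ and $\beta=1/j$ for a positive integer $j$, and take $M=N$ and $T=2\pi MN^{1/j}$. If $a_m=1$ and $b$ is the indicator function of the $j$th powers, then there is no oscillation and \eqref{eq:dls} is attained, although $M,N\leq T^{j/(j+1)}$.

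\begin{definition}
A pair $(\alpha,\beta)$ of non-zero real numbers is \emph{admissible} if it is not of the form $(1,1/j)$ or $(1/j,1)$ for a positive integer $j$.
\end{definition}

Our first result says that there are no further obstructions. For $0<\eta<1$, put
\begin{equation}\label{eq:delta}
\delta(\eta)=\frac{1}{5k(2k+1)2^k},\qquad\text{where } k=\lceil2/\eta\rceil.
\end{equation}

\begin{theorem}\label{thm:bilinear}
Let $(\alpha,\beta)$ be admissible and let $0<\eta<1$. If $M,N\leq T^{1-\eta}$, then
$$\sB(a,b)\ll_{\alpha,\beta,\eta}T^{1/2-\delta(\eta)}\norm a\norm b.$$
\end{theorem}

To compare this with earlier methods, let $M=N=T^c$. The trivial bound improves on \eqref{eq:dls} when $c<1/2$. The Cauchy--Schwarz inequality followed by an exponent pair $(\kappa,\lambda)$ (see \cite{GK}) does so when $c<(1-\kappa)/(1+\lambda-\kappa)$. This threshold is $5/9$ for the pair $(1/6,2/3)$, and the exponent pair conjecture would only raise it to $2/3$. Theorem~\ref{thm:bilinear} covers every $c<1$. The deeper estimates of \cite{FI} and of Robert and Sargos \cite{RS} concern sums in three or more variables, and they use the double large sieve as an ingredient.

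Theorem~\ref{thm:bilinear} can also be viewed as an uncertainty principle. Bourgain and Dyatlov \cite{BD} used nonlinearity to gain a small power over the volume bound for limit sets of Fuchsian groups. Cohen and Dyatlov \cite{CD} recently obtained such a gain for nonlinear phases and much more general sets, and they discuss arithmetic progressions in particular. For our sums the volume bound is the trivial bound $(MN)^{1/2}\norm a\norm b$, and when $c$ is close to $1$ we have to improve on it by almost $T^{1/2}$.

We apply our estimate to the divisor problem of Piltz. Let $d_4(n)$ be the number of ways to write $n$ as an ordered product of four positive integers. Then
$$\sum_{n\leq x}d_4(n)=xP(\log x)+\Delta_4(x),$$
where $P$ is a cubic polynomial with leading coefficient $1/6$. Hardy and Littlewood \cite{HL} deduced from the fourth moment of the Riemann zeta function that $\Delta_4(x)\ll x^{1/2+\varepsilon}$ (see also \cite[Chapter XII]{Ti}). Their method gives the average of $d_4$ on $(x,x+y]$ when $y$ exceeds $\sqrt x$ by a suitable power of $\log x$. The usual contour argument stops at the exponent $1/2$ even on the Lindel\"of hypothesis, so progress on higher moments, such as that of de Faveri and Pandey \cite{dFP}, does not affect it. As far as we know, the asymptotic formula has remained open for $y=\sqrt x$.

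\begin{theorem}\label{thm:divisor}
For every $\varepsilon>0$ there are $\delta>0$ and $x_0$ such that
$$\Big\lvert\sum_{x<n\leq x+y}d_4(n)-\frac16\,y\log^3x\Big\rvert\leq\varepsilon y\log^3x$$
whenever $x\geq x_0$ and $x^{1/2-\delta}\leq y\leq x$. In particular, the sum is asymptotic to $\frac16y\log^3x$ if $x^{1/2-o(1)}\leq y\leq x$.
\end{theorem}

We do not prove that $\Delta_4(x)\ll x^{1/2-\delta}$. We obtain a power saving for the factorizations whose four factors are of different sizes (see Theorem~\ref{thm:boxes} below), but only an upper bound for the remaining ones.

The idea of the proof is the following. After a Mellin transform, $\sB(a,b)$ becomes an inner product $\ip{f_1}{f_2}$. Since $m$ and $n$ are integers, each $f_i$ is almost fixed by a unitary flow at a finely spaced set of times. If the inner product is large, then repeated use of the Cauchy--Schwarz inequality shows that $f_1$ correlates with its images under long group commutators of the two flows. A commutator of the right length acts as a slowly oscillating phase, and averaging over it gives a contradiction. The differencing is an operator form of the method of Weyl and van der Corput, in the spirit of Bergelson \cite{Be}. The passage from products of flows to brackets of their generators is familiar from H\"ormander's work on hypoellipticity \cite{Ho}.

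\subsection*{Organization.} Section~\ref{sec:prelim} collects the standard tools that we need. In Section~\ref{sec:flows} we prove an uncertainty principle for two unitary flows on an abstract Hilbert space. We apply it to Dirichlet polynomials in Section~\ref{sec:mean}, where Theorem~\ref{thm:bilinear} is proved. Section~\ref{sec:divisor} contains the proof of Theorem~\ref{thm:divisor}.

\section{Preliminaries}\label{sec:prelim}

Only one oscillatory integral will occur. For $V\in C_c^\infty(0,\infty)$, $T\geq1$ and real $\xi$ and $\rho$, we write
$$\sJ(\xi,\rho)=\int_0^\infty V(z)e^{iT(\rho z-\xi\log z)}\,\dd z.$$

\begin{lemma}\label{lem:stationary}
Suppose that $V$ is supported in $[1/L,L]$.
\begin{enumerate}
\item[(a)] For $\xi,\rho>0$ we have $\sJ(\xi,\rho)=T^{-1/2}(e\rho/\xi)^{iT\xi}H(\xi,\rho)$, where $H$ and each of its derivatives are bounded on compact subsets of $(0,\infty)^2$, uniformly in $T$.
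\item[(b)] If $\rho=0$ or $\xi/\rho\notin[1/(2L),2L]$, then $\sJ(\xi,\rho)\ll_A(T\abs\xi+T\abs\rho)^{-A}$ for every $A>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), replace $z$ by $z\xi/\rho$ and then substitute $v=\sgn(z-1)\sqrt{\xi(z-1-\log z)}$. This gives $H(\xi,\rho)=T^{1/2}\int G(v,\xi,\rho)e^{iTv^2}\,\dd v$, where $G$ is smooth, independent of $T$, and compactly supported in $v$. The integral and its derivatives in $\xi$ and $\rho$ are $O(T^{-1/2})$. In (b) we have $\abs{\rho-\xi/z}\gg\abs\xi+\abs\rho$ on the support of $V$, and we integrate by parts.
\end{proof}

We write $D=-i\,\dd/\dd\xi$, so that $\theta(D)$ is the Fourier multiplier on $L^2(\bR)$ with symbol $\theta$. The next lemma is our source of almost invariant vectors.

\begin{lemma}\label{lem:multiplier}
Let $\lambda_m$ be finitely many real numbers at mutual distances at least $1/L$, let $w$ be smooth and supported in $[-L,L]$, and put $f(\xi)=w(\xi)\sum_ma_me^{i\lambda_m\xi}$. Then $\norm f\ll_L\norm w_{C^3}\norm a$. If $\theta$ is a bounded smooth function with $\theta(\lambda_m)=1$ for all $m$, then
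$$\norm{\theta(D)f-f}\ll_L\norm{\theta'}_\infty\norm w_{C^3}\norm a.$$
\end{lemma}

\begin{proof}
We have $\widehat f(\lambda)=\sum_ma_m\widehat w(\lambda-\lambda_m)$ and $\widehat w(\lambda)\ll\norm w_{C^3}(1+\abs\lambda)^{-3}$. Moreover, $\abs{\theta(\lambda)-1}\leq\norm{\theta'}_\infty\abs{\lambda-\lambda_m}$ for each $m$. By the Cauchy--Schwarz inequality and the spacing, the function $\sum_m\abs{a_m}(1+\abs{\lambda-\lambda_m})^{-2}$ has $L^2$-norm $O_L(\norm a)$. Both claims follow from Plancherel's theorem.
\end{proof}

We also need the first rules of the semiclassical calculus (e.g., \cite[Chapter 4]{Zw}). Let $0<h\leq1$. A \emph{symbol} is a smooth function $p(\xi,u)$ on $\bR^2$, possibly depending on $h$, such that $p$ and each of its derivatives are bounded uniformly in $h$. The operator
$$\Op(p)f(\xi)=\frac1{2\pi}\int p(\xi,h\lambda)\widehat f(\lambda)e^{i\lambda\xi}\,\dd\lambda$$
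is bounded on $L^2(\bR)$ uniformly in $h$. If $p$ and $q$ are symbols, then
\begin{equation}\label{eq:composition}
\Op(p)\Op(q)=\Op(pq-ih\,\partial_up\,\partial_\xi q+h^2r)
\end{equation}
for a symbol $r$. With $\{p,q\}=\partial_up\,\partial_\xi q-\partial_\xi p\,\partial_uq$, it follows that
\begin{equation}\label{eq:commutator}
\Big[\frac ih\Op(p),\frac ih\Op(q)\Big]=\frac ih\Op(\{p,q\}+hr)
\end{equation}
for another symbol $r$.

Finally, we record a case of Shiu's theorem \cite{Sh}. If $g$ is multiplicative with $0\leq g\leq d_4$, and if $x\geq2$ and $x^{1/4}\leq y\leq x$, then
\begin{equation}\label{eq:shiu}
\sum_{x<n\leq x+y}g(n)\ll\frac y{\log x}\exp\Big(\sum_{p\leq x}\frac{g(p)}p\Big)
\end{equation}
with an absolute implied constant.

\section{An uncertainty principle for two unitary flows}\label{sec:flows}

Throughout this section, $X_1$ and $X_2$ are bounded skew-adjoint operators on a Hilbert space. By a \emph{commutator of length $d$} we mean an operator
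$$[\cdots[[X_{i_1},X_{i_2}],X_{i_3}],\dots,X_{i_d}],\qquad i_1,\dots,i_d\in\{1,2\},$$
the commutators of length $1$ being $X_1$ and $X_2$. They are all skew-adjoint. Our goal is the following theorem.

\begin{theorem}\label{thm:flows}
Let $k\geq2$ be an integer, let $L\geq1$ and $0<h\leq1$, and put $S=h^{2/(2k+1)}$. Let $f_1$ and $f_2$ be vectors of norm at most $1$, and suppose that:
\begin{enumerate}
\item[(i)] every commutator of length at most $k+1$ has norm at most $L/h$;
\item[(ii)] for $i=1,2$ there is a number $0<\varepsilon_i\leq LS^2$ such that $\norm{e^{sX_i}f_i-f_i}\leq L\abs s$ for all $s\in\varepsilon_i\bZ$;
\item[(iii)] there are a commutator $Y$ of length $k$ and a vector $g$ such that $\norm g\leq L$ and $\norm{f_1-hYg}\leq Lh$.
\end{enumerate}
Then
$$\abs{\ip{f_1}{f_2}}\ll_{k,L}h^{1/(5k(2k+1)2^k)}.$$
\end{theorem}

We will only use times of size at most $S$. This scale is chosen so that
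\begin{equation}\label{eq:scale}
S^k/h=S^{-1/2}\qquad\text{and}\qquad S^{k+1}/h=S^{1/2}.
\end{equation}
Thus commutators of length $k$ still produce oscillation, while longer ones are negligible.

A \emph{word} is a product $U=e^{t_1Z_1}\cdots e^{t_nZ_n}$ with $t_\nu\in\bR$ and $Z_\nu\in\{X_1,X_2\}$. It is a unitary operator. It also has a \emph{formal series}, obtained by treating $X_1$ and $X_2$ as non-commuting indeterminates of degree $1$. We first relate the two.

\begin{lemma}\label{lem:words}
Assume \textup{(i)}. Let $U$ be a word with $n$ factors and $\abs{t_\nu}\leq S$ for all $\nu$. Suppose that its formal series is $1+tY$ up to terms of degree greater than $k$, where $t\in\bR$ and $Y$ is a commutator of length $k$. Then
$$\norm{U-e^{tY}}\ll_{n,k,L}S^{k+1}/h.$$
\end{lemma}

\begin{proof}
For $0\leq\lambda\leq1$, let $U(\lambda)$ be the word with each $t_\nu$ replaced by $\lambda t_\nu$. Then
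$$\Omega(\lambda):=U'(\lambda)U(\lambda)^{-1}=\sum_{\nu=1}^nt_\nu\,e^{\lambda t_1\ad Z_1}\cdots e^{\lambda t_{\nu-1}\ad Z_{\nu-1}}Z_\nu,$$
both for operators and for formal series. The map $e^{s\ad Z_\nu}$ is conjugation by a unitary operator, so it preserves norms. Hence, if $C$ is a commutator of length $d\leq k$, then Taylor's formula and (i) give
$$e^{s\ad Z_\nu}C=\sum_{r=0}^{k-d}\frac{s^r}{r!}(\ad Z_\nu)^rC+O\big(\abs s^{k+1-d}/h\big).$$
We apply this to each term of $\Omega(\lambda)$, starting with the innermost exponential. A commutator of length $d$ always occurs with a coefficient $O(S^d)$, and the outer conjugations do not enlarge the errors. Therefore $\Omega(\lambda)$ differs by $O(S^{k+1}/h)$ from the part of its formal series of degree at most $k$. By assumption, that part is $k\lambda^{k-1}tY$. It follows that
$$\frac{\dd}{\dd\lambda}\big(e^{-\lambda^ktY}U(\lambda)\big)=e^{-\lambda^ktY}\big(\Omega(\lambda)-k\lambda^{k-1}tY\big)U(\lambda)=O(S^{k+1}/h),$$
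and we integrate from $0$ to $1$.
\end{proof}

For the rest of the section we assume (i)--(iii), and implied constants may depend on $k$ and $L$. We may suppose that $h$ is small. Put $R_i=\lfloor S/\varepsilon_i\rfloor$, so that $R_i\varepsilon_i\asymp S$ and $R_i\gg1/S$. A \emph{random time of type $i$} is a random variable distributed as $\varepsilon_i(r-r')$, where $r$ and $r'$ are independent and uniform on $\{1,\dots,R_i\}$. Consider the random word
$$W=e^{s_1X_1}e^{s_2X_2}\cdots e^{s_{2k-1}X_1}e^{s_{2k}X_2},$$
where the $s_\nu$ are independent random times, of type $1$ for odd $\nu$ and of type $2$ for even $\nu$. This word lets us eliminate $f_2$.

\begin{lemma}\label{lem:start}
We have $\abs{\ip{f_1}{f_2}}^{2k}\leq\abs{\bE\ip{Wf_1}{f_1}}+O(S)$.
\end{lemma}

\begin{proof}
Let $E_i=\bE\,e^{sX_i}$, where $s$ is a random time of type $i$. Then $E_i=A_i^*A_i$ with $A_i=R_i^{-1}\sum_{r=1}^{R_i}e^{r\varepsilon_iX_i}$, so $0\leq E_i\leq1$. Since $1-\sqrt z\leq1-z$ on $[0,1]$, assumption (ii) gives
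$$\norm{E_i^{1/2}f_i-f_i}\leq\norm{E_if_i-f_i}\leq LS.$$
Put $G=E_1^{1/2}E_2E_1^{1/2}$. Then
$$\abs{\ip{f_1}{f_2}}=\abs{\ip{E_2^{1/2}E_1^{1/2}f_1}{f_2}}+O(S)\leq\ip{Gf_1}{f_1}^{1/2}+O(S).$$
As $0\leq G\leq1$ and $\norm{f_1}\leq1$, the spectral theorem and H\"older's inequality show that $\ip{Gf_1}{f_1}^k\leq\ip{G^kf_1}{f_1}$. Finally, $E_1^{1/2}G^kE_1^{1/2}=(E_1E_2)^kE_1$, and hence
$$\ip{G^kf_1}{f_1}=\ip{(E_1E_2)^kf_1}{f_1}+O(S)=\bE\ip{Wf_1}{f_1}+O(S).\qedhere$$
\end{proof}

The next lemma is the differencing step. Let $i_1,\dots,i_k$ be the indices of the commutator $Y$ in (iii).

\begin{lemma}\label{lem:differencing}
Let $t_1,\dots,t_k$ be independent, where $t_j$ is the difference of two independent random times of type $i_j$. Then
$$\abs{\bE\ip{Wf_1}{f_1}}^{2^k}\leq\abs{\bE\ip{e^{t_1\cdots t_kY}f_1}{f_1}}+O(S^{1/2}).$$
\end{lemma}

\begin{proof}
From the $j$th pair of factors of $W$, select the one with generator $X_{i_j}$. Call its time $\sigma_j$, and let $W_j$ be the product of all factors to its right. With $W_0=W$, we then have
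$$W_{j-1}=B_je^{\sigma_jX_{i_j}}W_j,\qquad 1\leq j\leq k,$$
where $B_j$ is a possibly empty product of unselected factors. Let $\sigma_j'$ be independent copies of the $\sigma_j$, and put $t_j=\sigma_j-\sigma_j'$. We define words $U_j$ by $U_1=e^{-\sigma_1'X_{i_1}}e^{\sigma_1X_{i_1}}$ and, for $2\leq j\leq k$, by
$$U_j=K_j(\sigma_j')^{-1}K_j(\sigma_j),\qquad\text{where } K_j(s)=e^{-sX_{i_j}}B_j^{-1}U_{j-1}B_je^{sX_{i_j}}.$$
Set $\gamma_j=\bE\ip{U_jW_jf_1}{W_jf_1}$, and write $\bE_j$ for the average over $\sigma_j$ alone.

Neither $B_1$ nor $W_1$ depends on $\sigma_1$, so the Cauchy--Schwarz inequality gives
$$\abs{\bE\ip{Wf_1}{f_1}}^2\leq\bE\,\norm{\bE_1e^{\sigma_1X_{i_1}}W_1f_1}^2=\gamma_1.$$
For $j\geq2$ we have $\gamma_{j-1}=\bE\ip{K_j(\sigma_j)W_jf_1}{W_jf_1}$. None of $U_{j-1}$, $B_j$ and $W_j$ depends on $\sigma_j$ or $\sigma_j'$, so in the same way
$$\abs{\gamma_{j-1}}^2\leq\bE\,\norm{\bE_jK_j(\sigma_j)W_jf_1}^2=\gamma_j.$$
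Consequently,
\begin{equation}\label{eq:iterated}
\abs{\bE\ip{Wf_1}{f_1}}^{2^k}\leq\gamma_k=\bE\ip{Uf_1}{f_1},\qquad\text{where } U=W_k^{-1}U_kW_k.
\end{equation}

Let $Y_j$ be the commutator with indices $i_1,\dots,i_j$. We claim that the formal series of $U_j$ is $1+t_1\cdots t_jY_j$ up to terms of degree greater than $j$. This is clear for $j=1$. If it holds for $j-1$, then $B_j^{-1}U_{j-1}B_j=1+Q$, where $Q$ equals $t_1\cdots t_{j-1}Y_{j-1}$ up to terms of degree greater than $j-1$. Modulo terms of degree greater than $j$, we thus have
$$K_j(s)\equiv1+Q+s\,t_1\cdots t_{j-1}[Y_{j-1},X_{i_j}],$$
and so
$$U_j=1+K_j(\sigma_j')^{-1}\big(K_j(\sigma_j)-K_j(\sigma_j')\big)\equiv1+t_1\cdots t_jY_j.$$
This proves the claim. Conjugation by $W_k$ does not change the terms of degree at most $k$ in $U_k$. Since $U$ has $O(1)$ factors, all with times of size at most $S$, Lemma~\ref{lem:words} and \eqref{eq:scale} give $\norm{U-e^{t_1\cdots t_kY}}\ll S^{1/2}$. We insert this in \eqref{eq:iterated}.
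\end{proof}

Only one operator is now left, and we can diagonalize it.

\begin{proof}[Proof of Theorem~\ref{thm:flows}]
Write $Y=iC/h$, so that $C$ is self-adjoint and $\norm C\leq L$. Let $\mu$ be the spectral measure of $C$ associated with $f_1$. Then
$$\bE\ip{e^{t_1\cdots t_kY}f_1}{f_1}=\int_{-L}^L\Gamma(c)\,\dd\mu(c),\qquad\text{where }\Gamma(c)=\bE\,e^{it_1\cdots t_kc/h}.$$
Put $\tau=S^{1/10}$. Applying the spectral projection of $C$ for $[-\tau,\tau]$ to (iii), we find that $\mu([-\tau,\tau])\leq(L\tau+Lh)^2\ll S^{1/5}$.

Suppose next that $\tau<\abs c\leq L$. Fix $t_1,\dots,t_{k-1}$ and put $\omega=t_1\cdots t_{k-1}c/h$. Write $\varepsilon=\varepsilon_{i_k}$ and $R=R_{i_k}$. By \eqref{eq:scale} we have $\abs\omega\varepsilon\ll S^{1/2}$, so $\abs\omega\varepsilon\leq\pi$. If $\omega\neq0$, then the average of $e^{i\omega t_k}$ over $t_k$ is
$$\Big\lvert\frac1R\sum_{r=1}^Re^{i\omega\varepsilon r}\Big\rvert^4\ll\min\Big(1,\frac1{\abs\omega S}\Big)\leq(\abs\omega S)^{-1/2}\leq\frac{S^{1/4}}{\tau^{1/2}}\prod_{j<k}\Big(\frac S{\abs{t_j}}\Big)^{1/2}.$$
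Each $t_j$ lies in $\varepsilon_{i_j}\bZ\cap[-2S,2S]$ and takes any given value with probability at most $1/R_{i_j}$. Hence it vanishes with probability $O(S)$, and the integral of $(S/\abs{t_j})^{1/2}$ over the event $t_j\neq0$ is $O(1)$. By independence, $\Gamma(c)\ll S+S^{1/4}\tau^{-1/2}\ll S^{1/5}$.

Thus $\int\Gamma\,\dd\mu\ll S^{1/5}$. Lemmas~\ref{lem:start} and~\ref{lem:differencing} now give $\abs{\ip{f_1}{f_2}}^{2k}\ll S^{1/(5\cdot2^k)}$, which is the assertion.
\end{proof}

\section{Mean values of Dirichlet polynomials and bilinear sums}\label{sec:mean}

Both of our main results will be deduced from the following estimate for the correlation of two Dirichlet polynomials against a factor of the form $(e/\xi)^{iT\xi}$.

\begin{theorem}\label{thm:mean}
Let $(\alpha,\beta)$ be admissible, let $0<\eta<1$, and let $L,T\geq1$. Suppose that $0<M,N\leq LT^{1-\eta}$, that $a_m=0$ unless $m/M\in[1/L,L]$, and that $b_n=0$ unless $n/N\in[1/L,L]$. If $c\in[1/L,L]$ and $w$ is a smooth function supported in $[1/L,L]$, then
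$$\int w(\xi)\sum_{m,n}a_mb_n\left(\frac{ec}\xi\Big(\frac mM\Big)^\alpha\Big(\frac nN\Big)^\beta\right)^{iT\xi}\dd\xi\ll_{\alpha,\beta,\eta,L}T^{-\delta(\eta)}\norm w_{C^3}\norm a\norm b.$$
\end{theorem}

The two flows will be generated by operators whose symbols, in the relevant region, are
$$p_1(\xi,u)=e^{u/\alpha}\qquad\text{and}\qquad p_2(\xi,u)=e^{-u/\beta}\xi^{1/\beta}.$$
Admissibility is used only in the next lemma.

\begin{lemma}\label{lem:brackets}
If $(\alpha,\beta)$ is admissible and $k\geq2$, then there are indices $i_1,\dots,i_k$ such that $\{\cdots\{p_{i_1},p_{i_2}\},\dots,p_{i_k}\}$ has no zeros in the half-plane $\xi>0$.
\end{lemma}

\begin{proof}
For integers $j,l\geq0$, put $r=j+l-1$ and $p_{j,l}=p_1^jp_2^l\xi^{-r}$. Differentiation gives
$$\{p_{j,l},p_1\}=\frac{\beta r-l}{\alpha\beta}\,p_{j+1,l},\qquad\{p_{j,l},p_2\}=\frac{j-\alpha r}{\alpha\beta}\,p_{j,l+1}.$$
Call the horizontal step from $(j,l)$ to $(j+1,l)$ \emph{blocked} if $l=\beta r$, and the vertical step from $(j,l)$ to $(j,l+1)$ \emph{blocked} if $j=\alpha r$. Since $\{p_1,p_2\}=p_{1,1}/(\alpha\beta)$, it is enough to find arbitrarily long paths from $(1,1)$ without blocked steps.

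If $\alpha=1$, then $\beta j\neq1$ for all $j\geq1$, and we use only horizontal steps. If $\beta=1$, we likewise use only vertical steps. If $\alpha+\beta=1$, then the two steps from a point are never both blocked, because that would imply $j+l=r$.

In the remaining case both $(2,1)$ and $(1,2)$ can be reached. We show by induction that two points can be reached on each level $r\geq2$. Suppose that $(j,l)$ and $(j',l')$ can be reached, where $j<j'$ and both lie on level $r$. On this level at most one horizontal and at most one vertical step is blocked. So at least one horizontal and one vertical step from our two points are open. The open steps can lead to a single point only if $(j',l')=(j+1,l-1)$, the vertical step from $(j,l)$ is blocked, and the horizontal step from $(j',l')$ is blocked. Then $j=\alpha r$ and $l-1=\beta r$, whence $\alpha+\beta=1$, which we have excluded.
\end{proof}

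\begin{proof}[Proof of Theorem~\ref{thm:mean}]
After replacing $M$ by $Mc^{-1/\alpha}$ and enlarging $L$, we may assume that $c=1$. We may also assume that $\norm w_{C^3}=\norm a=\norm b=1$. Put $h=1/T$ and $k=\lceil2/\eta\rceil$. For $m/M$ and $n/N$ in $[1/L,L]$, put
$$u_m=\alpha\log(m/M),\qquad v_n=-\beta\log(n/N).$$

We fix some real functions which depend only on $\alpha$, $\beta$ and $L$. Let $w_0\in C_c^\infty(0,\infty)$ equal $1$ on $[1/L,L]$. Let $\chi\in C_c^\infty(\bR)$ equal $1$ for $\abs u\leq\abs\alpha\log L$. Let $\psi\in C_c^\infty(\bR)$ equal $\xi\log\xi-\xi$ near $\supp w_0$. Let $q_1,q_2\in C_c^\infty(\bR)$ satisfy $q_1(u)=e^{u/\alpha}$ and $q_2(u)=e^{-u/\beta}$ on a large interval. We take this interval so large that it contains all $u_m$ and $v_n$, and that
\begin{equation}\label{eq:symbols}
q_1(u)=p_1(\xi,u),\qquad q_2(u-\psi'(\xi))=p_2(\xi,u)
\end{equation}
near $\supp w_0\times\supp\chi$.

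The integral in the theorem is the inner product in $L^2(\bR)$ of
$$f_1(\xi)=w(\xi)\sum_ma_me^{iu_m\xi/h}\qquad\text{and}\qquad f_2(\xi)=e^{i\psi(\xi)/h}w_0(\xi)\sum_n\overline{b_n}\,e^{iv_n\xi/h}.$$
The frequencies $u_m/h$ have gaps $\gg T/M\gg1$, and the frequencies $v_n/h$ have gaps $\gg T/N\gg1$. Hence $\norm{f_i}\ll1$ by Lemma~\ref{lem:multiplier}. Define
$$X_1=\frac ih\,q_1(hD),\qquad X_2=\frac ih\,e^{i\psi/h}q_2(hD)e^{-i\psi/h}.$$
These operators are bounded and skew-adjoint. It remains to check the hypotheses of Theorem~\ref{thm:flows} with constants depending only on $\alpha$, $\beta$, $\eta$ and $L$. That theorem, applied to suitable constant multiples of $f_1$ and $f_2$, then gives the result.

(i) We have $X_1=\frac ih\Op(q_1)$. Writing $q_2(hD)$ as a superposition of translations, we see that $X_2=\frac ih\Op(q)$, where
$$q(\xi,u)=\frac1{2\pi}\int\widehat{q_2}(z)\exp\Big(izu-i\,\frac{\psi(\xi+hz)-\psi(\xi)}h\Big)\,\dd z.$$
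Taylor's formula for $\psi$ and the rapid decay of $\widehat{q_2}$ show that $q(\xi,u)=q_2(u-\psi'(\xi))+hr$ for a symbol $r$. By \eqref{eq:commutator}, every commutator of length at most $k+1$ therefore has the form $\frac ih\Op(p+hr)$. Here $p$ is the corresponding Poisson bracket of $q_1(u)$ and $q_2(u-\psi'(\xi))$, and $r$ is a symbol. In particular, its norm is $O(1/h)$.

(ii) Put $\varepsilon_1=2\pi hM$ and $\varepsilon_2=2\pi hN$. Since $\eta\geq4/(2k+1)$, we have $\varepsilon_i\ll h^\eta\leq S^2$. Let $s\in\varepsilon_1\bZ$. Then $e^{sX_1}=\theta(D)$ with $\theta(\lambda)=e^{isq_1(h\lambda)/h}$, and $\norm{\theta'}_\infty\ll\abs s$. Because $m$ is an integer,
$$\theta(u_m/h)=e^{ism/(hM)}=1.$$
Lemma~\ref{lem:multiplier} gives $\norm{e^{sX_1}f_1-f_1}\ll\abs s$. Since $q_2(v_n)=n/N$, the same argument applied to $e^{-i\psi/h}f_2$ gives the bound for $f_2$.

(iii) Let $Y=\frac ih\Op(p+hr)$ be the commutator with the indices from Lemma~\ref{lem:brackets}. By \eqref{eq:symbols}, the function $p$, which does not depend on $h$, has no zeros on $\supp w_0\times\supp\chi$. Thus $w_0(\xi)\chi(u)/p(\xi,u)$ is a symbol. Put $g=-i\Op(w_0\chi/p)f_1$. Then $\norm g\ll1$, and by \eqref{eq:composition},
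$$hYg=w_0\,\chi(hD)f_1+O(h)=f_1+O(h).$$
In the last step we used Lemma~\ref{lem:multiplier} with $\theta(\lambda)=\chi(h\lambda)$, and that $w_0f_1=f_1$.
\end{proof}

The estimate for bilinear sums now follows by Mellin inversion.

\begin{proof}[Proof of Theorem~\ref{thm:bilinear}]
The numbers $z=(m/M)^\alpha(n/N)^\beta$ lie in a compact subinterval of $(0,\infty)$ which depends only on $\alpha$ and $\beta$. Choose $V\in C_c^\infty(0,\infty)$ with $zV(z)=1$ on this interval. For such $z$, Mellin inversion and Lemma~\ref{lem:stationary} give
$$e^{iTz}=\frac T{2\pi}\int\sJ(\xi,1)z^{iT\xi}\,\dd\xi=T^{1/2}\int w(\xi)\Big(\frac{ez}\xi\Big)^{iT\xi}\dd\xi+O(T^{-2}).$$
Here $w$ does not depend on $z$, is supported in a fixed compact subset of $(0,\infty)$, and satisfies $\norm w_{C^3}\ll1$. We multiply by $a_mb_n$, sum, and apply Theorem~\ref{thm:mean}. The error terms contribute $O(T^{-1}\norm a\norm b)$.
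\end{proof}

The exponential loss in \eqref{eq:delta} comes from the repeated use of the Cauchy--Schwarz inequality, as it does in Weyl's inequality. For Weyl sums this loss is removed by Vinogradov's method.

\begin{question}
Does Theorem~\ref{thm:bilinear} hold with a saving that is polynomial in $\eta$?
\end{question}

\section{The fourfold divisor function in short intervals}\label{sec:divisor}

We turn to Theorem~\ref{thm:divisor}. Fix a smooth function $V\geq0$, supported in $[1/2,2]$, such that $\sum_{j\in\bZ}V(z/2^j)=1$ for $z>0$. A \emph{box} is a quadruple $\bN=(N_1,\dots,N_4)$ of numbers from $\{1,2,4,\dots\}$. We put
$$d_\bN(n)=\sum_{n_1n_2n_3n_4=n}\,\prod_{i=1}^4V\Big(\frac{n_i}{N_i}\Big),\qquad\varrho_\bN(z)=\int_{(0,\infty)^3}V\Big(\frac z{z_1z_2z_3N_4}\Big)\prod_{i=1}^3V\Big(\frac{z_i}{N_i}\Big)\frac{\dd z_i}{z_i}.$$
Then $d_4=\sum_\bN d_\bN$, and $\varrho_\bN$ is the expected density of $d_\bN$. Given $x$ and $\eta$, we call a box \emph{separated} if, after reordering, $N_1\geq x^\eta$ and $N_{i+1}\geq x^\eta N_i$ for $i=1,2,3$. For these boxes we get below the square root by a power.

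\begin{theorem}\label{thm:boxes}
Let $0<\eta\leq1/10$ and put $\delta=\eta\,\delta(\eta/2)/10$. Let $\phi$ be a real smooth function supported in $[-1,2]$. If $x$ is large, $x^{1/2-\delta}\leq y\leq x^{1/2}$, and $\bN$ is separated, then
$$\sum_nd_\bN(n)\phi\Big(\frac{n-x}y\Big)=\int\varrho_\bN(z)\phi\Big(\frac{z-x}y\Big)\,\dd z+O_{\eta,\phi}(x^{1/2-4\delta}).$$
\end{theorem}

\begin{proof}
We may assume that $N_1<N_2<N_3<N_4$. We may also assume that $N_1N_2N_3N_4\asymp x$, since otherwise the sum and the integral both vanish. Put
$$F_i(t)=\sum_nV(n/N_i)n^{-it},\qquad F_i^0(t)=\int V(z/N_i)z^{-it}\,\dd z,$$
and $\omega(t)=\int\phi(v)(1+vy/x)^{it-1}\,\dd v$. By Mellin inversion, the difference between the sum and the integral is
\begin{equation}\label{eq:mellin}
\frac y{2\pi x}\int\omega(t)x^{it}\Big(\prod_{i=1}^4F_i(t)-\prod_{i=1}^4F_i^0(t)\Big)\,\dd t.
\end{equation}
For all $j\geq0$ and $A>0$, integration by parts gives
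$$t^j\omega^{(j)}(t)\ll(1+\abs ty/x)^{-A},\qquad F_i^0(t)\ll N_i(1+\abs t)^{-A}.$$

We split \eqref{eq:mellin} using the functions $V(\abs t/T)$, where $T$ runs over the powers of $2$. If $T\leq x^{\eta/2}$, then Poisson summation and $N_i\geq x^\eta$ show that $F_i-F_i^0=O(x^{-A})$. If $T>x^{\eta/2}$, then the product of the $F_i^0$ is negligible. The terms with $T>x^{1/2+2\delta}$ are negligible by the decay of $\omega$. Negative $t$ are handled by complex conjugation. It therefore suffices to show that
\begin{equation}\label{eq:target}
I:=\int w(\xi)x^{iT\xi}\prod_{i=1}^4F_i(T\xi)\,\dd\xi\ll_\varepsilon x^{1/2-5\delta+\varepsilon}
\end{equation}
for $x^{\eta/2}<T\leq x^{1/2+2\delta}$. Here $w(\xi)=(yT/x)\omega(T\xi)V(\xi)$, so $\norm w_{C^3}\ll1$.

We first group the variables. The consecutive ratios in the sequence
$$N_1N_2<N_1N_3<N_2N_4<N_3N_4$$
are at least $x^\eta$, so at most one of its terms lies in $(Tx^{-\eta/2},Tx^{\eta/2})$. After interchanging the labels $2$ and $3$ if necessary, neither $Q=N_1N_2$ nor $Q'=N_3N_4$ lies in this interval. With either labelling $Q'/Q\geq x^{2\eta}$, so $Q'\gg x^{1/2+\eta}$ exceeds $T$. Hence $Q'\geq Tx^{\eta/2}$.

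Next we reflect the long sums. Put $R_i=T/(2\pi N_i)$. For $\xi\in[1/2,2]$, Poisson summation and Lemma~\ref{lem:stationary} give
$$F_i(T\xi)=N_i^{1-iT\xi}\sum_{r\in\bZ}\sJ\Big(\xi,\frac r{R_i}\Big)=\frac{N_i}{T^{1/2}}\sum_{r\geq1}H_0\Big(\xi,\frac r{R_i}\Big)\Big(\frac{er}{N_iR_i\xi}\Big)^{iT\xi}+O(x^{-A}),$$
where $H_0(\xi,\rho)$ is $H(\xi,\rho)$ times a fixed smooth cutoff supported in $1/16\leq\rho\leq16$. By Mellin inversion in $\rho$, we can write $H_0(\xi,\rho)=\int H_\tau(\xi)\rho^{i\tau}\,\dd\tau$, where the $C^3$-norm of $H_\tau$ on $[1/2,2]$ is $O((1+\abs\tau)^{-2})$. In estimating $I$, we may thus replace any $F_i(T\xi)$ by
\begin{equation}\label{eq:reflected}
\frac{N_i}{T^{1/2}}\sum_{R_i/16\leq r\leq16R_i}c_r\Big(\frac{er}{N_iR_i\xi}\Big)^{iT\xi},\qquad\abs{c_r}=1,
\end{equation}
at the cost of replacing $w$ by another function on $[1/2,2]$ with bounded $C^3$-norm.

We make this replacement for $i=3,4$, and let $m$ be the product of the two new variables. Then $m\asymp M$, where $M=R_3R_4\leq Tx^{-\eta/2}$. The resulting coefficients $a_m$ are bounded by the divisor function, so $\norm a\ll x^\varepsilon M^{1/2}\ll x^\varepsilon T/\sqrt{Q'}$. There are two cases.

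If $Q\leq Tx^{-\eta/2}$, we leave $F_1$ and $F_2$ as they are, let $n$ be the product of their variables, and put $N=Q$. The integral becomes
$$\frac{Q'}T\int w(\xi)\sum_{m,n}a_mb_n\left(\frac{ec}\xi\Big(\frac mM\Big)^{1/2}\Big(\frac nN\Big)^{-1/2}\right)^{2iT\xi}\dd\xi,$$
where $c=(x/(QQ'))^{1/2}\asymp1$ and $\norm b\ll x^\varepsilon\sqrt Q$.

If $Q\geq Tx^{\eta/2}$, we use \eqref{eq:reflected} for $i=1,2$ as well, and put $N=R_1R_2\leq Tx^{-\eta/2}$. The integral becomes
$$\frac{QQ'}{T^2}\int w(\xi)\sum_{m,n}a_mb_n\left(\frac{ec}\xi\Big(\frac mM\Big)^{1/4}\Big(\frac nN\Big)^{1/4}\right)^{4iT\xi}\dd\xi,$$
where $c=(x/(QQ'))^{1/4}\asymp1$ and $\norm b\ll x^\varepsilon T/\sqrt Q$.

The pairs $(1/2,-1/2)$ and $(1/4,1/4)$ are admissible, and in both cases $M,N\leq T^{1-\eta/2}$ because $T\leq x$. Theorem~\ref{thm:mean}, with $2T$ or $4T$ in place of $T$, yields
$$I\ll x^{2\varepsilon}(QQ')^{1/2}T^{-\delta(\eta/2)}\ll x^{1/2-5\delta+2\varepsilon}.$$
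As $\varepsilon$ is arbitrary, this proves \eqref{eq:target}.
\end{proof}

For the other boxes we use an upper bound. We detect factors of similar size by a Fourier integral, a device that goes back to Hooley \cite{Hoo}.

\begin{lemma}\label{lem:unseparated}
Let $0<\eta\leq1/10$. If $x$ is large in terms of $\eta$ and $x^{2/5}\leq y\leq x^{1/2}$, then
$$\sum_{\bN\text{ not separated}}\ \sum_{x-y<n\leq x+2y}d_\bN(n)\ll\eta y\log^3x$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
Put $\ell=2\eta\log x$. By symmetry, it suffices to count the quadruples with product in $(x-y,x+2y]$ for which either $n_1\leq2x^\eta$ or $\abs{\log(n_1/n_2)}\leq\ell$. By \eqref{eq:shiu} for the threefold divisor function, the number of the first kind is
$$\ll\sum_{n_1\leq2x^\eta}\frac y{n_1}\log^2x\ll\eta y\log^3x.$$

For the second kind, note that the function
$$v\mapsto\ell\int_{-1/\ell}^{1/\ell}(1-\ell\abs\tau)e^{i\tau v}\,\dd\tau=\left(\frac{\sin(v/2\ell)}{v/2\ell}\right)^2$$
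is non-negative, and is at least $1/2$ for $\abs v\leq\ell$. Their number is therefore at most
$$2\ell\int_{-1/\ell}^{1/\ell}\sum_{x-y<n\leq x+2y}\abs{g_\tau(n)}\,\dd\tau,\qquad\text{where } g_\tau(n)=\sum_{n_1n_2n_3n_4=n}\Big(\frac{n_1}{n_2}\Big)^{i\tau}.$$
The function $\abs{g_\tau}$ is multiplicative, it is bounded by $d_4$, and $\abs{g_\tau(p)}=2+2\cos(\tau\log p)$. For $\abs\tau\leq1$ we have
$$\exp\Big(\sum_{p\leq x}\frac{\cos(\tau\log p)}p\Big)\asymp\Big\lvert\zeta\Big(1+\frac1{\log x}+i\tau\Big)\Big\rvert\ll\min\Big(\log x,\frac1{\abs\tau}\Big).$$
By \eqref{eq:shiu}, the number in question is thus
$$\ll\ell y\log x\int\min(\log x,1/\abs\tau)^2\,\dd\tau\ll\eta y\log^3x.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisor}]
Let $0<\eta\leq1/10$, take $\delta$ from Theorem~\ref{thm:boxes}, and let $x$ be large. We may assume that $y\leq x^{1/2}$, since a longer interval can be cut into pieces with lengths between $x^{1/2}/2$ and $x^{1/2}$.

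The function $\sum_{j\geq0}V(z/2^j)$ lies between the indicator functions of $[1,\infty)$ and $[1/2,\infty)$. Comparison with the volume of a simplex gives
$$\sum_\bN\varrho_\bN(z)=\frac16\log^3x+O(\log^2x)\qquad\text{for }x-y\leq z\leq x+2y.$$
Each $\varrho_\bN$ is bounded by an absolute constant. Only the $O(\log^3x)$ boxes with $N_1N_2N_3N_4\asymp x$ contribute, and $O(\eta\log^3x)$ of these are not separated.

Let $\phi$ be smooth and supported in $[-1,2]$, with $0\leq\phi\leq1$. We apply Theorem~\ref{thm:boxes} to the separated boxes and Lemma~\ref{lem:unseparated} to the others. Since $x^{1/2-4\delta}\leq yx^{-3\delta}$, we obtain
$$\sum_nd_4(n)\phi\Big(\frac{n-x}y\Big)=\Big(\frac16\int\phi(v)\,\dd v+O(\eta)\Big)y\log^3x$$
for $x$ large in terms of $\eta$ and $\phi$, with an absolute implied constant. We use this for a minorant and a majorant of the indicator function of $(0,1]$ whose integrals are within $\eta$ of $1$. The theorem follows on taking $\eta$ small in terms of $\varepsilon$.
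\end{proof}

When all four $N_i$ are close to $x^{1/4}$ and $T$ is close to $x^{1/2}$, every product of two of the sums has length about $T$, both before and after reflection. The times at which our vectors are almost invariant are then no longer small, and Theorem~\ref{thm:flows} does not apply. For this reason the following classical question remains open.

\begin{question}
Is there a $\delta>0$ such that $\Delta_4(x)\ll x^{1/2-\delta}$?
\end{question}

\end{document}
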